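# A supramenable group of exponential growth, and what KMS spectra detect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated supramenable group of exponential growth. We also prove that $G\times G$ is never supramenable when $G$ has exponential growth. Together these results answer both of Rosenblatt's 1974 questions on supramenability in the negative. In contrast, we show that Monod's fixed-point property for cones and the Christensen–Vaes rigidity of KMS spectra each characterize subexponential growth among finitely generated groups.

## 1. Introduction

Let a countable group $G$ act on a compact metric space $K$, and let $\Omega:G\times K\to\mathbb R$ be a continuous cocycle. A probability measure $\mu$ is *$\beta$-conformal* if
$$\int \varphi(h\cdot x)\,e^{\beta\Omega(h,x)}\,d\mu(x)=\int\varphi\,d\mu\qquad(h\in G,\ \varphi\in C(K)).$$
The *KMS spectrum* is the set of $\beta$ for which such a measure exists. Equivalently, it is the set of $\beta$ for which the associated flow on $C(K)\rtimes_rG$ has a $\beta$-KMS state.

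Call $G$ *subexponential* if all its finitely generated subgroups have subexponential growth. Christensen and Vaes [CV] proved that the KMS spectrum is then $\{0\}$, $[0,\infty)$, $(-\infty,0]$ or $\mathbb R$. For certain wreath products they realized every closed set containing $0$. Those groups grow exponentially, but they also contain paradoxical subsets. Which of these two features governs the existence of equilibrium measures? Behind this question lies an older one: are the two features different at all?

A group $G$ is *supramenable* if every nonempty $E\subset G$ has measure $1$ for some invariant, finitely additive, possibly infinite measure on $G$. Monod [M] introduced the intermediate *fixed-point property for cones*:
$$\text{subexponential}\ \Longrightarrow\ \text{fixed-point property for cones}\ \Longrightarrow\ \text{supramenable}.$$
Rosenblatt [R] asked whether every supramenable group is subexponential, and whether supramenability is preserved by direct products. Monod asked the product question for his property.

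**Previous results.** The three properties coincide for solvable groups [R] and for elementary amenable groups [C], where exponential growth produces a free subsemigroup. Kellerhals, Monod and Rørdam [KMR] characterized supramenability by the absence of Lipschitz embedded binary trees. They also characterized it by invariant Radon measures and by the Roe algebra. Bartholdi and Erschler [BE2] found such trees in certain permutational wreath products of exponential growth. To my knowledge it was not known whether either implication above is reversible, and both product questions were open.

**Theorem A.** There is a finitely generated supramenable group of exponential growth.

**Theorem B.** For a group $G$, the following are equivalent.

1. $G$ is subexponential.
2. $G$ has the fixed-point property for cones.
3. $G\times G$ is supramenable.

If $G$ is finitely generated, they are also equivalent to each of the following.

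4. Every KMS spectrum of $G$ is $\{0\}$, $[0,\infty)$, $(-\infty,0]$ or $\mathbb R$.
5. Every KMS spectrum of $G$ that contains all large $\beta$ contains all $\beta>0$.

**Corollary C.** Supramenability is not preserved by direct products, and it does not imply the fixed-point property for cones. The fixed-point property for cones is preserved by finite direct products.

By [KMR, Theorem 1.1], every cocompact action of the group in Theorem A on a locally compact space has a nonzero invariant Radon measure, and its Roe algebra has no properly infinite projection. So invariant measures do not detect exponential growth, whereas KMS states do.

### Results used

A *binary tree in $G$* is an injective map from the infinite rooted binary tree to $G$ whose increments $(\text{parent})^{-1}(\text{child})$ lie in a finite set.

- $G$ is supramenable if and only if it contains no binary tree [KMR, Proposition 3.4]. The result is stated there for the Cayley tree of $F_2$, and each of the two trees has an injective Lipschitz map into the other.
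- $G$ has the fixed-point property for cones if and only if every bounded $f\ge0$, $f\neq0$, has an invariant integral [M, Theorem 7]. This means an invariant positive linear form $I$ with $I(f)=1$, defined on the functions dominated by finite sums of translates of $f$.
- In Theorem B, (1) implies (2) by [M, Theorem 8], (3) by [R], and (4) by [CV, Theorem A]. Clearly (4) implies (5).
- We use two growth estimates for the first Grigorchuk group, recalled in Section 3.

### Method

The group in Theorem A is a permutational lamplighter group. Some words reach new lamps at a linear rate, but every word has long pauses during which it reaches few lamps. The pauses are forced by the *gates* of Section 4, which are the main new ingredient.

Inverted orbits and their use in growth estimates come from [BE1]. Placing generators far apart, so that using them costs travel time, is an idea I know from Kassabov–Pak [KP] and Brieussel–Zheng [BZ]. Lemma 6.1 is related to Lyons's subperiodic trees [L], and its proof uses the dyadic pigeonholing familiar from Bourgain's work. The record times in Section 7 are as in Pliss's lemma. The implication (4)$\Rightarrow$(1) alone can also be obtained from Patterson's construction of conformal measures.

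## 2. Reduction to inverted orbits

In Sections 2–5, groups act on the right and words are read from left to right. Subwords are consecutive, and $w_t$ is the prefix of $w$ of length $t$. We imagine a *particle* starting at each point $v$. At time $t$ it is at $vw_t$. The *inverted orbit*
$$O(w,o)=\{ow_t^{-1}:0\le t\le|w|\}$$
is the set of particles that visit $o$. Its size does not increase on passing to a subword.

**Proposition 2.1.** Let a finitely generated group $H$ of subexponential growth act on a set $\mathcal X$, and let $o\in\mathcal X$. Assume:

**(a)** there are arbitrarily long words $w$ with $|O(w,o)|\ge|w|/2$;

**(b)** for each $\varepsilon>0$, every sufficiently long word has a subword $u$ with $|O(u,o)|\le\varepsilon|u|$.

Let $W\le(\bigoplus_{\mathcal X}\mathbb Z/2)\rtimes H$ be generated by $H$ and the lamp at $o$. Then $W$ is supramenable and has exponential growth.

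*Proof.* By inserting lamp switches into $w$ we can light exactly the subsets of $O(w,o)$. This gives $2^{|O(w,o)|}$ elements of length at most $2|w|+1$, so (a) implies exponential growth.

Suppose $W$ contains a binary tree with increments in a finite set $S$. Write each element of $S$ using lamp switches and between $1$ and $r$ generators of $H$, for a fixed $r$. For a sequence $\mathbf s$ of $n\geq 1$ elements of $S$, let $u(\mathbf s)$ be the concatenated word with the switches deleted. Call $\mathbf s$ *poor* if $|O(u(\mathbf s),o)|\le\varepsilon n$. This forces $n\ge1/\varepsilon$. Let $b_n$ be the number of elements of $W$ that are products of poor sequences of length $n$.

To bound $b_n$, record the $H$-component of the product after every $L$ terms and at the end. By subexponential growth we can fix $L$ so that there are at most $1.04^n$ records for large $n$. Given the record, the inverted orbit lies in a known set of at most $Mn$ points, where $M$ does not depend on $n$ or $\varepsilon$. The lit lamps form a subset of size at most $\varepsilon n$, which leaves at most $(eM/\varepsilon)^{\varepsilon n}$ choices. Hence, for sufficiently small $\varepsilon<1$, we have $b_n\le1.1^n$ for all $n$, and
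$$\sum_n b_n(2/3)^{n-1}\le1/2.$$

We now use the standard count for avoiding forbidden subwords. Let $g_n$ be the number of tree vertices of depth $n$ whose increment sequence has no poor consecutive subsequence. By injectivity, each vertex has at most $b_j$ descendants reached by a poor sequence of length $j$. Thus
$$g_{n+1}\ge2g_n-\sum_{j=1}^{n+1}b_jg_{n+1-j},$$
and induction gives $g_{n+1}\ge\frac32g_n$. So there are arbitrarily long $\mathbf s$ with no poor consecutive subsequence.

For long $\mathbf s$, however, (b) gives a subword $u$ of $u(\mathbf s)$ with $|O(u,o)|\le\varepsilon|u|/(4r)$. Then $|u|\ge4r$, so $u$ contains the words of at least $|u|/r-2\ge|u|/(2r)$ consecutive terms of $\mathbf s$. These terms form a poor sequence, a contradiction. ∎

## 3. Building blocks

### The Grigorchuk group

Let $\Gamma$ be the first Grigorchuk group, with its standard generating involutions $s_1,\dots,s_4$. In the usual Gray-code numbering, the orbit of the ray $1^\infty$ is $X=X_\infty=\{0,1,2,\dots\}$, with the following action.

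- $s_1$ exchanges $2i$ and $2i+1$.
- $s_2,s_3,s_4$ fix $0$. For $i\ge1$, two of them exchange $2i-1$ and $2i$, and the third fixes both points. Which two depends only on the 2-adic valuation $v_2(i)$ modulo $3$.

The $n$-th level of the rooted tree is $X_n=\{0,\dots,2^n-1\}$. It has the same rules, except that $s_2,s_3,s_4$ fix $2^n-1$; the set $X_0$ is a fixed point. For $j\le n$, the equivariant projection $\phi_j:X_n\to X_j$ reduces modulo $2^{j+1}$ and identifies $v$ with $2^{j+1}-1-v$.

The *splitting level* of two distinct points is the least $j$ for which their $\phi_j$-images differ. It is $\Gamma$-invariant. The points $0$ and $2^j-1$ have splitting level $j$.

The group $\Gamma$ has subexponential growth [G]. By [BE1, Proposition 4.4], $\Gamma$-words of length at most $T$, where $T\ge1$, satisfy
$$|O(w,0)|\le CT^{0.8}\tag{3.1}$$
in $X$, and hence in every $X_n$.

A *port* is a point of $X_n$, $n\le\infty$, of the form $l2^j-1$ with $1\le l\le32$ and $j\ge0$.

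**Lemma 3.1.** Uniformly over all $n$ and all ports $p$, we have $|O(w,p)|\le C'T^{0.98}$ for $\Gamma$-words of length at most $T$. The labelled balls of radius $T$ around ports have $O(\log^2T)$ pointed isomorphism types.

*Proof.* Let $p=l2^j-1$. Suppose $2^j\le T^{0.1}$. Choose a word $g$ of length at most $32T^{0.1}$ with $pg=0$, and insert $gg^{-1}$ at every time in $w$. Every visitor of $p$ now visits $0$, so (3.1) gives the bound $O(T^{0.88})$.

Otherwise, cut $w$ into $O(T^{0.9})$ pieces of length at most $T^{0.1}$. In each piece, the visitors of $p$ start within distance $2^j$ of $p$. On that set $\phi_{j-1}$ is at most six-to-one, and $\phi_{j-1}(p)=0$. So each piece has $O(T^{0.08})$ visitors.

For the second claim, take $J$ minimal with $2^J>2T+2$. If $j\ge J$, the ball depends only on $v_2(p+1)$ modulo $3$ and on whether $p$ is an endpoint. If $j<J$, there are at most $32J$ choices of $p$, and the ball depends only on $p$ and $\min(n,J+6)$. ∎

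### Blocks, junctions and lanes

Let $\mathbb F$ be the free product of $\Gamma$ and the free group on ten letters. These are eight *lane letters* $a,b,c,d_1,d_2,d_3,d_4,x$ and two *junction letters* $\sigma,\theta$.

Fix $n\ge5$ and put $N=2^n$. Assign to the $i$-th lane letter $\ell$ the port $p_\ell=(16+i)2^{n-5}-1$ of $X_n$. Call the points $2^j-1$, $0\le j\le n$, *junction ports*. Each $p_\ell$ is at distance at least $2^{n-5}$ from the other seven and from every junction port.

Let $Z$ be a set on which each lane letter acts by a permutation. Unspecified permutations are trivial, and that of $x$ is always trivial. The *block* $X_n\times Z$ has the following action. The group $\Gamma$ acts on the first coordinate. A lane letter $\ell$ sends $(p_\ell,z)$ to $(p_\ell,z\ell)$ and fixes all other points. The sets $X_n\times\{z\}$ are called *sheets*.

A *junction* is a pair of junction ports on different sheets, exchanged by $\sigma$ or by $\theta$. Each sheet will contain at most one end of a junction. The junction letters fix all other points.

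Let $g_t\in\Gamma$ be the product of the $\Gamma$-letters of $w_t$. At time $t$, the point $(v,z)$ is in *lane* $vg_t^{-1}\in X_n$. A particle changes lane only by crossing a junction. An occurrence of $\ell^{\pm1}$ at time $t$ acts on the single lane $p_\ell g_t^{-1}$, in all blocks of order $n$ simultaneously.

Multiplying $N$ conjugates of $\ell$ by $\Gamma$-words, one for each lane, gives a word $\bar\ell$ of length at most $2N^2$. It acts on these blocks by $(v,z)\mapsto(v,z\ell)$.

## 4. Gates

A *gate of order $n$* is a finite transitive $\mathbb F$-set $U$ made of blocks $X_n\times Z$ and $\sigma$-junctions, with $\theta$ acting trivially. It comes with a union of sheets $R$, an *entrance* $e\notin R$ and an *exit* $f\in R$. Both $e$ and $f$ are the port $0$ of a sheet without junctions.

We use three definitions.

- A particle is *stamped* when $x$ is applied while the particle is at a point $(p_x,z)\in R$.
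- An *arrival* is a time at which the particle at $e$ is there for the first time, or has visited $R$ since its previous visit to $e$. Time $0$ is always an arrival.
- A *loop* is a word without $x^{-1}$ that becomes trivial in $\mathbb F$ when all letters $x$ are deleted.

The next proposition provides gates that deliver freshly stamped particles at an average rate independent of $\eta$, although no word sustains an arrival rate above $\eta$.

**Proposition 4.1.** Let $n\ge5$, $N=2^n$, $V\ge1$ and $0<\eta<1$. There is a gate of order $n$ with the following properties.

**(G1)** The entrance is the point $(0,0)$ of a block $X_n\times\mathbb Z/3D_1$, where $D_1\ge\max(NV,1/\eta)$. In this block $a$ adds $1$ and the other lane letters are trivial. Its only junction is on a sheet $z\in[D_1,2D_1]$. We call the points $(0,iN)$, $0\le i<V$, the *reading positions*.

**(G2)** There is a $\theta$-free loop with $M\ge1$ marked times and length at most $132N^3VM$, with the following property. Say that a particle is *read* when it occupies a reading position at a marked time. Then each particle is stamped before its first reading and between any two of its readings.

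**(G3)** Every sufficiently long word has a subword $u$ with at most $\eta|u|$ arrivals.

### Construction

Put $\delta=\eta/(32N)$. Choose integers $q\ge24N^2/\eta$, $T_0\ge\max(NV,1/\eta)$, and $J$ with $(1-1/q)^J\le\delta^2$. Set
$$T_j=q^jT_0,\qquad D_j=4T_{j-1}\quad(1\le j\le J),\qquad m=T_J,\qquad D=4m.$$
The gate is a row of $JN$ *cables* followed by a *terminal block*.

**Cables.** The cables are numbered $1,\dots,JN$ and grouped into $J$ consecutive *stages* of $N$ cables each. A cable in stage $j$ is a block $X_n\times\mathbb Z/3D_j$ in which $a$ adds $1$. Its *entry sheet* is $z=0$. Cable $i$ also has a *departure sheet* $z_i\in[D_j,D_j+N)$, which is chosen in the proof of (G2).

Put $j(i)=n-v_2(i)$ if $N\nmid i$, and $j(i)=0$ otherwise. The letter $\sigma$ exchanges port $0$ on the departure sheet of cable $i$ with port $2^{j(i)}-1$ on the entry sheet of the next block. The entrance is the point $(0,0)$ of cable $1$, so (G1) holds. The number of points in the first $j$ stages is at most
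$$6N^2D_j\le\eta T_j.\tag{4.1}$$

**Terminal block.** Let a $\Gamma$-word $w$ act on $X_\nu$, where $\nu\ge2$. A *trip* is a piece of a particle's trajectory that runs from $2^\nu-1$ to $0$ and visits neither point in between. Let $\tau(w)$ be the total number of trips of all particles, and put
$$\kappa=\sup_{|w|>0}\tau(w)/|w|>0.$$
Then $\kappa\to0$ as $\nu\to\infty$. Indeed, in $2^\nu$ consecutive steps each particle completes at most one trip, so by (3.1) at most $C2^{0.8\nu}$ trips are completed. Moreover $\tau(w)=0$ when $|w|<2^\nu-1$.

Let $\Xi$ be a disjoint union of copies of $\{\pm1\}^{\mathbb Z/4m}$, with the shift $(\xi a)(h)=\xi(h+1)$ on each copy. Choose $\nu$ large, and then the number of copies, so that $|\Xi|$ exceeds the number of points in all the cables and
$$1\le\kappa|\Xi|\le2.\tag{4.2}$$

Put $Y=\Xi\times\mathbb Z/4D$. The terminal block is $X_n\times Z$ with $Z=Y\times X_\nu$. The lane letters act on $Z$ by
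$$(\xi,z,v)a=(\xi a,z,v),\qquad(\xi,z,v)b=(\xi,z+\xi(0),v),$$
$$(\xi,z,v)d_i=\begin{cases}(\xi,z,vs_i)&\text{if }z=iD,\\(\xi,z,v)&\text{otherwise.}\end{cases}$$
The letter $c$ is supported on $Y\times\{0\}$, and is chosen so that $ac$ is a single cycle on that set.

Call $X_n\times Y\times\{0\}$ the *dock*, and put $R=X_n\times Y\times\{2^\nu-1\}$. The entry sheet is any sheet of the dock, and the exit is port $0$ on any sheet of $R$. Each block is transitive, so the gate is transitive.

### Proof of (G2)

For $y\in X_n$, choose a $\Gamma$-word $g_y$ of length less than $N$ with $yg_y=0$, and put $\sigma_y=g_y\sigma g_y^{-1}$. Let *round $t$*, for $t\geq1$, be the word $\bar a\,\bar c\,\sigma_{t\bmod N}$.

Follow the particle starting at $e$ through successive rounds. Suppose that after $t$ rounds it has just reached the entry sheet of cable $i$, with first coordinate $y$. Choose $z_i$ so that $t+z_i\equiv y\pmod N$. The particle advances one sheet per round, and in round $t+z_i$ it crosses to the next block.

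It therefore enters the dock after $t_0\le|\Xi|$ rounds. After rounds $t_0,\dots,t_0+|Y|-1$ it lies on distinct sheets of the dock.

Let $\pi$ be the product of the first $N$ rounds, so that $|\pi|\le6N^3$. The reading positions are $e,e\pi,\dots,e\pi^{V-1}$. The points $e\pi^i$ with $t_0\le iN<t_0+|Y|$ are distinct points of the dock. Among these indices $i$, choose
$$M_0=\lfloor|Y|/(NV)\rfloor\ge|Y|/(2NV)$$
disjoint groups of $V$ consecutive integers.

The *scan* is the word $\pi^{-I}\pi^I$ with $I=\lfloor2|Y|/N\rfloor$. For the first index $i$ of each group, mark the time just after $\pi^{-i}$. The scan is trivial in $\mathbb F$ and has length at most $24N^2|Y|$. It reads $VM_0$ distinct particles, all of which start in the dock.

Next, the word $E_i=(\bar d_i\bar b)^{4D}$ applies $s_i$ to the $X_\nu$-coordinate of every point of the terminal block, and preserves the other coordinates. Choose a $\Gamma$-word $w$ with $\tau=\tau(w)\ge\kappa|w|/2>0$. Replace each letter $s_i$ of $w$ by $\bar xE_i$, and insert a scan each time $w$ completes a trip.

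The word $\bar x$ stamps all of $R$. So at the start of each scan, every particle in the dock has been stamped, and has been stamped since any earlier scan that read it.

Finally, take the word obtained so far, delete its letters $x$, and append the inverse of the result. This gives a loop with $M=\tau M_0$ marked times. By (4.2), $|w|\le2\tau|\Xi|$, so the length of the loop is at most
$$2\big(18DN^2|w|+24N^2|Y|\tau\big)\le66N^2|Y|\tau\le132N^3VM.\qquad∎$$

### Proof of (G3)

Let $w$ have length $T$, a multiple of $m$. Assume that for each $1\le j\le J$, every subword of length $T_j$ has more than $\eta T_j$ arrivals. It suffices to show that $w$ has at most $\eta T$ arrivals when $T$ is large.

For each lane $y$, let $h_y(t)$ be the signed number of letters $a^{\pm1}$ that have acted on lane $y$ by time $t$.

**Step 1. On every time interval of length $T_j$, every $h_y$ has oscillation at least $D_j$.**

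By (4.1), the interval has more arrivals than the first $j$ stages have points. So either a particle that starts beyond stage $j$ visits $e$, or some particle arrives twice. In both cases a particle travels from beyond stage $j$ to $e$.

A *passage* through a row of cables is a piece of trajectory that stays in that row and runs from the last departure sheet to the first entry sheet. We have just found a passage through stage $j$.

We claim the following for $0\le l\le n$. Along a passage through cables $i2^l+1,\dots,(i+1)2^l$, the image of the lane under $\phi_{n-l}$ is constant. Moreover, for every lane $y$ with that image, the passage contains a passage through a single cable in lane $y$.

This is clear for $l=0$. Let $l>0$. Crossing the internal junction after cable $i'$ replaces the lane by one that splits from it at level $n-v_2(i')$. This level equals $n-l+1$ at the middle junction and is larger at the other internal junctions. So $\phi_{n-l}$ of the lane is constant. Of the two possible values of $\phi_{n-l+1}$, one is taken throughout the left half of the row and the other throughout the right half. The passage contains a passage through each half, so the claim follows by induction.

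Taking $l=n$, we see that for every lane $y$ the particle passes through some cable $i$ of stage $j$ in lane $y$. During that passage $h_y$ changes by an integer congruent to $-z_i$ modulo $3D_j$. Such an integer has absolute value at least $D_j$.

**Step 2. In each interval $(im,(i+1)m]$, the function $h_y$ takes any given value at most $\delta^2m$ times.**

Fix a value $h$, and divide an interval of length $T_j$ into $q$ intervals of length $T_{j-1}$. By Step 1, at some time $|h_y-h|\ge2T_{j-1}$. Since $h_y$ is 1-Lipschitz, it avoids $h$ throughout one of the $q$ subintervals. Iterating from $j=J$ down to $j=1$ gives the bound $(1-1/q)^Jm\le\delta^2m$.

**Step 3. Cancellation in the terminal block.**

Call the sets $\{(y,\xi,z)\}\times X_\nu$ *fibres*. The letters $c$ and $\sigma$ move no point of the terminal block outside the dock. Ignore them for now. The other letters permute the fibres, and we name each fibre by its initial position.

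At time $t$, the $\mathbb Z/4D$-coordinate of fibre $(y,\xi,z)$ is $z+S_{y,\xi}(t)$, where
$$S_{y,\xi}(t)=\sum_{t'}\pm\,\xi(h_y(t')).$$
The sum runs over the times $t'\le t$ at which $b^{\pm1}$ acts on lane $y$.

On $(im,(i+1)m]$, distinct values of $h_y$ are distinct modulo $4m$. The increment of $S_{y,\xi}$ on this interval therefore has the form $\Delta_iS=\sum_hn_h\xi(h)$. Here $\sum|n_h|\le m$, and $|n_h|\le\delta^2m$ by Step 2. Averaging over $\xi\in\Xi$ gives
$$\mathbb E_\xi|\Delta_iS|\le\Big(\sum_hn_h^2\Big)^{1/2}\le\delta m.\tag{4.3}$$

The letters $d_i^{\pm1}$ make each fibre execute a $\Gamma$-word on $X_\nu$. Let $\rho(y,\xi,z)$ be the number of maximal runs of equal letters in that word.

Between two consecutive runs, $z+S_{y,\xi}$ travels between consecutive multiples of $D=4m$. Sample this path at the times divisible by $m$. Since the path is 1-Lipschitz, some sampled step during that travel crosses a point of $D\mathbb Z+2m+\frac12$. As $z$ ranges over $\mathbb Z/4D$, the $i$-th sampled step makes $4|\Delta_iS|$ such crossings in total. By (4.3),
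$$\sum_{y,\xi,z}\rho(y,\xi,z)\le N|\Xi|(4D+4\delta T).$$

Shortening each run to length $1$ or $2$, keeping its parity, does not change the number of trips. So a fibre with $\rho$ runs has at most $2\kappa\rho$ trips. By (4.2), all fibres together have at most $16N(D+\delta T)$ trips.

Now restore $c$ and $\sigma$. Between two arrivals, a particle visits $R$ and later reaches the dock. From its last visit to $R$ until it next reaches the dock, $c$ and $\sigma$ do not move it, so it makes one of the trips just counted. Distinct arrivals give distinct trips. The number of arrivals is therefore at most
$$|U|+16ND+\eta T/2,$$
which is at most $\eta T$ for large $T$. ∎

## 5. Proof of Theorem A

Let $U_0=\{o\}$, with exit $f_0=o$. We will choose gates $U_1,U_2,\dots$ of increasing orders $n_k$, with entrances $e_k$ and exits $f_k$. On $B=\bigsqcup_kU_k$, let $\theta$ exchange $f_k$ and $e_{k+1}$ for every $k$. The other letters fix $o$.

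Give each particle counters indexed by $k\ge0$. The letter $x$ adds $1$ to counter $0$ of the particle at $o$, and adds $1$ to counter $k$ of each particle it stamps in $U_k$. This defines an action of $\mathbb F$ on
$$\widetilde B=B\times\bigoplus_{k\ge0}\mathbb Z.$$
Let $H$ be the image of $\mathbb F$ in $\operatorname{Sym}(\widetilde B)$. We will apply Proposition 2.1 to the quotient
$$\mathcal X=B\times\bigoplus_{k\ge0}\mathbb Z/P_k,$$
with base point $(o,0)$ and suitable integers $P_k$.

Start all counters at zero. A *colour* of a word is a pair (particle of $B$, its current counters) seen at $o$. The size of the inverted orbit equals the number of colours.

We also need truncations. Put $B_k=U_0\sqcup\dots\sqcup U_k$ and $B_k^+=B_k\sqcup X$. Here $\theta$ exchanges $f_k$ with $0\in X$, and otherwise only $\Gamma$ moves points of $X$. Adding counters gives
$$\widetilde B_k=B_k^+\times\mathbb Z^{k+1},\qquad\mathcal X_k=B_k^+\times\prod_{j<k}\mathbb Z/P_j\times\mathbb Z.$$

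### Controlling the growth of $H$

Let $\Sigma$ be the disjoint union of all $\mathbb F$-sets of the following two kinds, with $n,n'\le\infty$. In both, $\Gamma$ acts as usual and unmentioned letters act trivially.

- **(L)** $X_n\times\mathbb Z$, where one lane letter adds $1$ over one port.
- **(J)** $X_n\sqcup X_{n'}$, where one junction letter exchanges a port of $X_n$ with a port of $X_{n'}$.

**Lemma 5.1.** The image $H_k$ of $\mathbb F$ in $\operatorname{Sym}(\Sigma\sqcup\widetilde B_k)$ has subexponential growth.

*Proof.* Let $|w|\le T$, and let $g$ be the word formed by the $\Gamma$-letters of $w$. There are subexponentially many possible values of $g$. It remains to count the possible actions of $wg^{-1}$.

In a set of kind (L) with port $p$, the element $wg^{-1}$ adds an integer in $[-T,T]$ over each point of $O(g,p)$, and does nothing else. In a set of kind (J), it is a product of transpositions $(pg_t^{-1},p'g_t^{-1})$, so it is supported on $O(g,p)\sqcup O(g,p')$.

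These inverted orbits lie in balls of at most $2T+1$ points. By Lemma 3.1, each such $\mathbb F$-set allows $\exp O(T^{0.98}\log T)$ possibilities. Two of them with the same active letter and isomorphic $T$-balls at their ports give corresponding actions. So only $O(\log^4T)$ of them need to be counted.

On $\widetilde B_k$, the element $wg^{-1}$ permutes $B_k\cup O(g,0)$ and adds a vector in $[-T,T]^{k+1}$ over each of these points. This allows $\exp O(T^{0.8}\log T)$ possibilities. The product of all these bounds is $e^{o(T)}$. ∎

**Lemma 5.2.** If $|w|<2^{n_{k+1}-5}$ and $w$ is trivial in $H_k$, then $w$ is trivial in $H$.

*Proof.* Call the following subsets of $B$ *sites*:

- the set $B_k\cup\{e_{k+1}\}$;
- each junction outside that set;
- each set $\{p_\ell\}\times Z$ in a block of $U_j$ with $j>k$.

Letters outside $\Gamma$ preserve each site and do nothing outside the sites. Each sheet contains at most one end of a junction, so distinct sites are at distance at least $2^{n_{k+1}-5}$. Hence a trajectory under $w$ meets at most one site.

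If it meets the first site, it is a copy of a trajectory in $\widetilde B_k$. If it meets a junction, it is a copy of a trajectory in a set of kind (J). Otherwise it is the image of a trajectory in a set of kind (L) under $(v,i)\mapsto(v,z\ell^i)$. When $\ell=x$ and the sheet lies in the set $R$ of $U_j$, the coordinate $i$ is added to counter $j$. In every case the trajectory closes up, counters included. ∎

### An upper bound on colours

**Lemma 5.3.** Suppose a word has $A$ arrivals in the isolated gate $U_{k+1}$, where $\theta$ acts trivially. Then it has at most $P_0\cdots P_k(|B_k|+A)$ colours in $\mathcal X$.

*Proof.* The *type* of a particle consists of its initial position and its current counters of index greater than $k$. Each type accounts for at most $P_0\cdots P_k$ colours, and types do not change inside $B_k$.

Regard the particles of the isolated gate as *carriers*, each loaded with the actual particle at its position. The type of a carrier's load can change only at the entrance or in $R$.

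Suppose a carrier is at the entrance at a time that is not an arrival. Then its load has just come from $B_k$, or has the same type as at the carrier's previous visit. By induction on time, every type seen in $B_k\cup\{e_{k+1}\}$ was in $B_k$ at time $0$, or was the load of a carrier at an arrival. There are at most $|B_k|+A$ such types. ∎

### The induction

Put $\mu_k=\frac12+2^{-k-1}$. Suppose we have chosen $U_0,\dots,U_k$, the integers $P_0,\dots,P_{k-1}$, and a nonempty loop $\omega_k$ such that
$$\omega_k^i\text{ has at least }\mu_k\,i\,|\omega_k|\text{ colours in }\mathcal X_k,\text{ for every }i\ge1.\tag{5.1}$$
For $k=0$ we take $\omega_0=x$ and set $n_0=5$. We make the next choices in the following order.

**1. The order.** By Lemma 5.1, choose $r_k\ge1$ such that the ball of radius $r_k$ in $H_k$ has at most $\exp(r_k/(k+1))$ elements. Choose $n=n_{k+1}>n_k$ with
$$2^{n-5}>\max(2r_k,|\omega_k|),$$
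and put $N=2^n$.

Let $Q\subset B_k^+$ be the set of particles that visit $o$ during $\omega_k$, and put $V=|Q|$. Identify the points of $X$ near $0$ with the corresponding points of the next entrance sheet. As in Lemma 5.2, the particles of $Q$ have the same trajectories under $\omega_k$ whichever further gates we attach. The same holds for powers of $\omega_k$, since a loop returns every particle to its starting point.

**2. A transfer word.** Consider $B'=B_k\sqcup(X_n\times\mathbb Z)$. The new block is an infinite cable in which $a$ adds $1$, and $\theta$ exchanges $f_k$ with $(0,0)$. We claim that $\mathbb F$ induces every finitely supported even permutation of $B'$.

Put $L=|B_k|!$. The word $\bar a^{L}$ is trivial on $B_k$ and translates the cable by $L$. So for $i\ne0$, the commutator of $\theta$ and $\bar a^{iL}$ is a 3-cycle on $\{f_k,(0,0),(0,iL)\}$.

Join two points if they lie in the support of a 3-cycle induced by $\mathbb F$. The connected components form an invariant partition, and one of them is infinite. By transitivity they are all infinite. The component of $o$ is preserved by $\theta$, which has finite support, and by the other letters, which fix $o$. So there is only one component. Since 3-cycles with connected supports generate the alternating group, the claim follows.

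In particular, some $x$-free word $u$ carries $\{(0,iN):0\le i<V\}$ onto $Q$ in $B'$.

**3. The modulus.** Choose $I>k$ so large that
$$\frac{I|\omega_k|}{I|\omega_k|+2|u|+132N^3V}\ge\frac{\mu_{k+1}}{\mu_k},\tag{5.2}$$
and put $P_k=I|\omega_k|+1$.

**4. The gate.** Choose $\eta>0$ with
$$1/\eta>|u|+NV,\qquad P_0\cdots P_k(|B_k|+1)\,\eta\le\frac1{k+1}.\tag{5.3}$$
Let $U_{k+1}$ be the gate given by Proposition 4.1 for $n,V,\eta$. By (G1), particles that start at the reading positions cannot reach the first departure sheet during $u$. So $u$ still carries the reading positions onto $Q$.

**5. The loop.** Take the loop of (G2), and insert $u\,\omega_k^I\,u^{-1}$ at each of its $M$ marked times. The result is a loop $\omega_{k+1}$ of length at most
$$M\big(I|\omega_k|+2|u|+132N^3V\big).$$

We verify (5.1) for $k+1$. The loop of (G2) contains no $\theta$, and each insertion returns all particles to their places. So the readings are those described in (G2).

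During the part $\omega_k^I$ of an insertion, the $V$ particles being read follow the trajectories of $Q$, each with a fixed offset in its counters. Counter $k$ increases by less than $P_k$, so reducing it modulo $P_k$ identifies no colours. By (5.1), this part shows at least $\mu_kI|\omega_k|$ colours.

Counter $k+1$ never decreases. By (G2), it strictly increases between two readings of the same particle, also when they occur in different copies of $\omega_{k+1}$. So the colours counted in different insertions are distinct, and $\omega_{k+1}^i$ has at least $iM\mu_kI|\omega_k|$ colours. By (5.2), this proves (5.1) for $k+1$.

### Conclusion

By Lemma 5.2, the ball of radius $r_k$ in $H$ has at most $\exp(r_k/(k+1))$ elements for every $k$. Ball sizes are submultiplicative, so $H$ has subexponential growth.

By choices 1 and 3, the word $\omega_k^I$ has at least $I|\omega_k|/2$ colours in $\mathcal X$. This gives condition (a) of Proposition 2.1.

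By (G3), every sufficiently long word has a subword $v$ with $1\le A\le\eta|v|$ arrivals in $U_{k+1}$. By Lemma 5.3 and (5.3), $v$ has at most $|v|/(k+1)$ colours. This gives condition (b).

Proposition 2.1 now proves Theorem A. ∎

## 6. Cones and KMS spectra

By Theorem A, exponential growth need not produce a tree that branches at bounded intervals. It does always produce one that branches at a positive proportion of its levels.

For $A\subset\{1,2,\dots\}$, let $\mathcal T_A$ be the rooted tree in which a vertex of depth $i-1$ has two children if $i\in A$, and one child otherwise. Write $A(i)=|A\cap[1,i]|$.

**Lemma 6.1.** If $G$ is not subexponential, there are $p\in(0,1]$, a set $A$ with $A(i)\ge pi$ for all $i$, and an injective map $\mathcal T_A\to G$ whose increments lie in a finite set $S$.

*Proof.* Take a geodesic spanning tree of a Cayley graph of a finitely generated subgroup of exponential growth. By submultiplicativity, its $n$-th level has at least $\lambda^n$ vertices for some $\lambda>1$. Keep only the levels divisible by $r$. Each vertex then has at most $\Delta=d^r$ children, where $d$ is the degree of the Cayley graph. Fix $r$ with $\lambda^r\ge4(1+\log_2\Delta)$.

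Truncate this tree at depth $n$, and prune it level by level from the leaves upward. At each level, group the vertices that have surviving children by the integer part of $\log_2$ of their number of surviving children. Keep the group with the most surviving children in total. Trim each of its vertices to the corresponding power of two.

Each level costs a factor of at most $2(1+\log_2\Delta)$ in the number of leaves. We obtain a spherically symmetric subtree with at least $2^n$ leaves. It branches at $2pn$ or more levels, where $2p=1/\log_2\Delta$. Keep two children at each branching, and let $A_n$ be the set of branching levels.

Let $i_0$ minimize $A_n(i)-pi$ on $[0,n]$. Then $n-i_0\ge pn$, and the subtree below a vertex of depth $i_0$ satisfies the required inequality at each of its depths. Translate its root to the identity, let $n\to\infty$, and apply König's lemma. ∎

**Proof of (2)$\Rightarrow$(1).** Suppose $G$ is not subexponential, and identify $\mathcal T_A$ with its image in $G$. Define $f=2^{pi-A(i)}$ on vertices of depth $i$, and $f=0$ elsewhere. Then $0\le f\le1$. For $s\in S$, let $f_s$ be the restriction of $f$ to the vertices whose last increment is $s$. We have
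$$\sum_sf_s\le f,\qquad\sum_sf_s(gs)=2^pf(g)\quad(g\in G).\tag{6.1}$$
A right-invariant integral with $I(f)=1$ would give $2^p\le1$. Inversion exchanges left and right translations, so $G$ fails the fixed-point property for cones. ∎

**Proof of (5)$\Rightarrow$(1).** Let $G$ be finitely generated of exponential growth. Enlarge $S$ to a finite symmetric generating set, and keep $f$ and $f_s$ as above. Put $\lambda=1/(2|S|)$ and
$$F(g)=\sup_hf(h)\lambda^{|g^{-1}h|}.$$
Then $0<F\le1$ and $f\le F$. Moreover
$$\lambda\le F(gs)/F(g)\le\lambda^{-1},\qquad F(g)\le f(g)+\lambda\sum_sF(gs).\tag{6.2}$$
Choose $\varepsilon>0$ with $e^\varepsilon<2^p$. For a function $\varphi$ on $G$, write $\varphi^*(g)=\varphi(g)e^{-\varepsilon|g|}$.

Let $C(K)\subset\ell^\infty(G)$ be the unital $C^*$-algebra generated by all right translates of $f/F$, of the functions $f_s/F$, and of the functions $g\mapsto\log(F^*(gs)/F^*(g))$. It is separable. The formulas
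$$h\cdot g=gh^{-1},\qquad\Omega(h,g)=\log\big(F^*(gh^{-1})/F^*(g)\big)$$
extend to an action of $G$ on $K$ and a continuous cocycle.

For all large $\beta$, the function $(F^*)^\beta$ is summable. After normalization it defines a $\beta$-conformal measure.

Suppose there were a $1$-conformal measure $\mu$. Then $I(\varphi)=\int(\varphi/F^*)\,d\mu$ is a right-invariant positive linear form on $F^*C(K)$, and $I(F^*)=1$. By (6.1), $2^pI(f^*)\le e^\varepsilon I(f^*)$, so $I(f^*)=0$. Then (6.2) gives $1\le\lambda e^\varepsilon|S|<1$, a contradiction.

So this KMS spectrum contains all large $\beta$ but does not contain $1$. ∎

## 7. Direct squares

It remains to prove (3)$\Rightarrow$(1). Assume $G$ is not subexponential, and take $A,p,S$ from Lemma 6.1. The idea is that one coordinate of $G\times G$ branches while the other crosses a long stretch without branching. We first construct a random path that is unpredictable at all scales, and then extract a binary tree from it.

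**Lemma 7.1.** There is $\gamma>0$ with the following property. There are arbitrarily long random paths $(Z_t)$ in $G\times G$, with increments in one fixed finite set and adapted to a filtration $(\mathcal F_t)$ of finite $\sigma$-algebras, such that
$$\mathbb P(Z_t=z\mid\mathcal F_s)\le2^{2-\gamma(t-s)}\qquad(s<t,\ z\in G\times G).$$

*Proof.* A *ray* is the word of increments along a uniformly random infinite path from the root of $\mathcal T_A$. It uses one fair bit at each position in $A$. By injectivity, the product of its first $i$ letters determines the bits used so far.

Fix an integer $L\ge2/p$. Let $0=i_0<i_1<\cdots$ be the strict record times of $\psi(i)=A(i)-pi/2$. Since $pi_l/2\le\psi(i_l)\le l$, we have
$$i_l\le Ll,\qquad|A\cap(j,i_l]|\ge(i_l-j)/L\quad(0\le j<i_l).\tag{7.1}$$
For every $n$, a maximizer $k$ of $2Lk-i_k$ on $[0,2n]$ satisfies
$$n\le k\le2n,\qquad i_k-i_{k-l}\le2Ll\quad(0\le l\le k).\tag{7.2}$$
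We cut each ray into *pieces* $b_1,b_2,\dots$ at the times $i_l$.

**The procedure.** One *step* multiplies one coordinate on the right by a letter of $S\cup S^{-1}\cup\{1\}$. We define a procedure $\operatorname{Write}(u)$ by induction on $|u|$. Its net effect is to multiply a specified coordinate by $u$, and the other coordinate by a *residue* word of length at most $|u|/4$.

If $|u|\le16L$, write $u$ directly.

Otherwise, take $k$ as in (7.2) for $n=\lceil|u|/(16L)\rceil$. Then $i_k\le|u|/4$ and $k\le|u|\le16Lk$. Split $u=u_1\cdots u_k$ with $1\le|u_l|\le16L$, by a rule depending only on $|u|$. Take a new independent ray $b_1b_2\cdots$, called the *helper* of this call, and start with an empty list of letters. For $l=1,\dots,k$, perform the following *round*.

1. Call $\operatorname{Write}(b_l)$ in the other coordinate. This leaves a residue $z_l$ in our coordinate.
2. Put $z_l^{-1}$ at the front of the list and $u_l$ at its back.
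3. Remove the first $17L$ letters of the list, or all of them if there are fewer, and write them directly in our coordinate.

By (7.2), the last $l$ rounds add at most $16Ll+Ll/2$ letters to the list. If the list were nonempty after the final round, the $l$ rounds since it was last empty would have removed $17Ll$ letters, which is impossible. So the net effect is as stated, with residue $b_1\cdots b_k$.

**Timing.** The schedule depends only on lengths, so it is deterministic. By induction, a call lasts at most $2i_k+|u|+i_k/4\le2|u|$ steps. By (7.1) and (7.2), the first $l$ rounds last at most $21Ll$ steps, and so do the last $l$ rounds. Each unfinished round $l$ has a letter of $u_l$ still unwritten. Hence:

$(\ast)$ The remaining duration of a call is at most $21L$ times the number of unwritten letters of $u$.

Letters of $u$ are written only when all residues created in that coordinate during the call have been cancelled. Applying this to the subcalls $\operatorname{Write}(b_l)$ gives:

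$(\ast\ast)$ Throughout a call, the coordinate in which its helper is written equals $g\cdot(\text{written prefix of the helper})\cdot g'$, where $g$ and $g'$ depend only on other rays.

**The estimate.** Run $\operatorname{Write}(u)$ for a long word $u$ of identity letters. Let $Z_t$ be the position after $t$ steps, and let $\mathcal F_t$ be generated by the bits used so far.

Given $s<t$, take the innermost non-direct call whose time span contains $[s,t]$. Let $t'$ be the last time in $(s,t]$ at which a piece of its helper is completed. If there is none, put $t'=s$.

Suppose $\nu$ letters of this helper are written in $(s,t']$. That interval consists of final parts of subcalls, each preceded by at most $17L$ list steps. By $(\ast)$, $t'-s\le38L\nu$. By (7.1), the helper uses at least $(t'-s)/(38L^2)$ new bits in the interval.

The interval $(t',t]$ consists of at most $17L$ list steps, possibly followed by part of an unfinished subcall. If that subcall is absent or direct, then $t-t'\le33L$. Otherwise it began after $s$, because our call is innermost. It has then completed at least $(t-t')/(21L)-2$ rounds, each of which uses a new bit of its own helper.

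In all cases, some call in progress at time $t$ has a helper that uses at least $(t-s)/(76L^2)-2$ new bits in $(s,t]$. Condition on all other bits. By $(\ast\ast)$, $Z_t$ is an injective function of these new bits. This proves the lemma with $\gamma=1/(76L^2)$. ∎

**Lemma 7.2.** Let $d\ge2$. Consider a finite labelled rooted tree with all leaves at the same depth, and with a probability distribution on the children of each non-leaf vertex. Assume that, starting from any vertex, any given label appears after exactly $i\ge1$ steps with probability at most $(12d)^{-i}$. Suppose each non-leaf vertex has an ordered list of $d$ sets of children, possibly overlapping, each of probability at least $1/2$.

Then one can select a $d$-ary subtree of full height, taking one child from each set in order, with the following property. The label of each selected vertex $v$ differs from the label of every selected vertex that precedes $v$ in depth-first order and is no deeper than $v$.

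*Proof.* We prove a stronger statement by induction on the height. Let $E_0,E_1,\dots$ be sets of labels, and let $v$ be a vertex with
$$\Phi(v)=\sum_{i\ge0}4^i\,\mathbb P_v(\text{the label after }i\text{ steps lies in }E_i)<1.$$
Then a selection below $v$ exists whose labels at relative depth $i$ also avoid $E_i$.

The hypothesis implies that the label of $v$ is not in $E_0$. Select the children of $v$, together with their subtrees, one at a time. Before each selection, enlarge each $E_i$ with $i\ge1$ by all labels already selected at relative depth at most $i$, including the label of $v$. In total this adds at most $2d^i$ labels to $E_i$. So $\Phi(v)$ increases by at most $\sum_{i\ge1}2\cdot3^{-i}=1$.

Compute $\Phi$ for the children using the enlarged sets $E_1,E_2,\dots$. Its mean is less than $2/4$. So the next prescribed set contains a child with $\Phi<1$, and the induction hypothesis applies to that child. ∎

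**Proof of (3)$\Rightarrow$(1).** Sample the paths of Lemma 7.1 at the multiples of a large constant, so that the conditional probability bound after $i$ sampled steps is at most $288^{-i}$. Label the tree of histories by the position in $G\times G$.

Apply Lemma 7.2 with $d=24$, taking every prescribed set to be the set of all children. We obtain an ordered 24-ary tree whose labels are distinct on each level.

With uniform probabilities, this tree satisfies the hypothesis of Lemma 7.2 for $d=2$. Apply the lemma again, with the last twelve children as the first set and the first twelve as the second.

The resulting binary tree satisfies the conclusion of the lemma for both the left-to-right and the right-to-left depth-first order. If $v'\ne v$ is no deeper than $v$, then $v'$ precedes $v$ in one of these two orders. So all labels are distinct.

The increments lie in a fixed finite set, and the height is arbitrary. By König's lemma, $G\times G$ contains a binary tree, so it is not supramenable. This completes the proof of Theorem B. ∎

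Corollary C follows by applying Theorem B to the group of Theorem A, and from the fact that a product of two subexponential groups is subexponential.
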